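\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{a4,amssymb,amsfonts,theorem}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{rem}[thm]{Remark}

\newenvironment{pf}{\noindent\textit{Proof.}}{\hfill q.e.d.\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\tp}{\tilde{\phi}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Global rigidity of hyperbolic cone-3-manifolds\\ up to finite ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

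\begin{abstract}
\noindent We show that a closed hyperbolic cone-3-manifold with cone-angles $<2\pi$ is determined up to isometry by its topological type and its holonomy representation. The singular locus may be an arbitrary graph, and if it is a link no bound on the cone-angles is needed. As a consequence, global rigidity, established by Kojima and Weiss for cone-angles $\leq\pi$, holds up to finite ambiguity in the whole range $(0,2\pi)$: there are at most $C^t$ cone-manifolds with given topological type and cone-angles, where $t$ is the size of a triangulation. We do not decide whether there can be more than one. The proof uses no deformation of the cone-manifold structure. We show that the preimage of a half-space under the developing map has acyclic components, that these components can be read off from the holonomy, and that they determine the developing map by an inversion formula of Radon type.
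\end{abstract}

\section{Introduction}

Let $X$ be a closed, connected, orientable hyperbolic cone-3-manifold, cf.~\cite{CHK}. Thus $X$ is glued from finitely many geodesic tetrahedra, and a small ball around any point is a truncated hyperbolic cone over a spherical cone-surface homeomorphic to $S^2$, the link of that point. The singular locus $\Sigma$, which we assume to be nonempty, consists of circles and of edges joining vertices of valence at least three. A circle is allowed to have cone-angle $2\pi$. The smooth part $M=X\setminus\Sigma$ has a developing map and a holonomy representation
$$
\dev:\tM\rightarrow\Hyp^3\,,\qquad \hol:\pi_1M\rightarrow\Isom^+\Hyp^3\,.
$$
The homeomorphism type of the pair $(X,\Sigma)$ is called the {\em topological type} of $X$.

The local deformation theory is understood up to cone-angle $2\pi$. The following is due to C.~Hodgson and S.~Kerckhoff for links, cf.~\cite{HK}, and to H.~Weiss and G.~Montcouquiol for graphs, cf.~\cite{Wei2}, \cite{Mon} and also \cite{MM}.

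\begin{thm}[local rigidity]\label{local}
Suppose that all cone-angles of $X$ are $<2\pi$, or that $\Sigma$ is a link and all cone-angles are $\leq2\pi$. Then every sufficiently close hyperbolic cone-manifold structure on $(X,\Sigma)$ with the same cone-angles is equivalent to the given one. In particular its holonomy is conjugate to $\hol$.
\end{thm}

The corresponding global statement was proved by S.~Kojima for links, cf.~\cite{Koj}, and by H.~Weiss for graphs, cf.~\cite{Wei1}, in half of this range.

\begin{thm}[global rigidity: cone-angles $\leq\pi$]\label{small}
Two closed orientable hyperbolic cone-3-manifolds with the same topological type and the same cone-angles are isometric, provided that these angles are $\leq\pi$.
\end{thm}

One expects Theorem \ref{small} to remain true up to $2\pi$, see \cite{MWYY} for a recent statement of this conjecture. Beyond $2\pi$ there are infinitesimally flexible examples, due to A.~Casson and I.~Izmestiev, cf.~\cite{Izm}. The proofs of Theorem \ref{small} decrease the cone-angles to $0$. They depend on the fact that for angles $\leq\pi$ the singular locus cannot run into itself along the way, cf.~also \cite{BLP}. For larger angles it can, as K.~Yoshida has shown, cf.~\cite{Yos1}. For cone-manifolds glued from ideal or hyperideal tetrahedra along a fixed triangulation, rigidity holds for all angles by the work of F.~Luo and T.~Yang, cf.~\cite{LY}.

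For cone-angles $>\pi$, global rigidity could fail in two ways. Different holonomy representations might have the same cone-angles, or different cone-manifolds might have the same holonomy. Theorem \ref{local} limits the first possibility to finitely many representations. It says nothing about the second, and no compactness theorem is available to take its place, since there is no a priori bound for how close $\Sigma$ comes to itself.

The second possibility does occur in dimension 2. Consider a hyperbolic cone-surface with two very close cone-points whose angles lie in $(\pi,2\pi)$. A circle surrounding both has a neighbourhood isometric to an annulus in a cone of some angle $\alpha<2\pi$. If we cut along the circle and reglue with a rotation by $2\pi k$, $k\in\mathbb{Z}$, the holonomy and the cone-angles do not change. But the surface depends on $2\pi k$ modulo $\alpha$, and in general we obtain infinitely many different ones.

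Our main result is that nothing of this kind happens in dimension 3. We call $X$ {\em admissible} if every edge which ends at a vertex has cone-angle $<2\pi$. There is no condition on the circles in $\Sigma$.

\begin{thm}[holonomy rigidity]\label{main}
Let $X_0$ and $X_1$ be admissible hyperbolic cone-3-manifolds and let $\phi:(X_0,\Sigma_0)\rightarrow(X_1,\Sigma_1)$ be a homeomorphism. Suppose that $\hol_1\circ\,\phi_*$ and $\hol_0$ are conjugate in $\Isom\Hyp^3$. Then there is an isometry $(X_0,\Sigma_0)\rightarrow(X_1,\Sigma_1)$ which induces $\phi_*:\pi_1M_0\rightarrow\pi_1M_1$ up to an inner automorphism.
\end{thm}

The holonomy is usually neither discrete nor faithful. Note also that we do not assume the cone-angles to agree. The holonomy of a meridian only records the cone-angle modulo $2\pi$, yet for a link the whole representation determines the angle itself. The theorem extends to singularities of Dehn surgery type, cf.~Remark \ref{dehn}.

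Together with local rigidity we obtain:

\begin{thm}[global rigidity up to finite ambiguity]\label{finite}
There is a universal constant $C$ with the following property. Let $X$ be a closed orientable 3-manifold, triangulated with $t$ tetrahedra, and let $\Sigma$ be a graph in the 1-skeleton. Prescribe cone-angles in $(0,2\pi)$ along $\Sigma$, or in $(0,2\pi]$ if $\Sigma$ is a link. Then up to isometry there are at most $C^t$ hyperbolic cone-manifold structures on $(X,\Sigma)$ with these cone-angles.
\end{thm}

To our knowledge even finiteness was not known in this generality. Theorem \ref{finite} falls short of the conjecture, which asks for the bound $1$, and we do not prove that bound. What remains is a question about finitely many representations. Indeed, let $\mathcal{C}(X,\Sigma)$ be the set of admissible structures on $(X,\Sigma)$, taken up to isometries which induce an inner automorphism of $\pi_1M$. Theorem \ref{main} immediately gives:

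\begin{cor}[deformation space]\label{embed}
The holonomy map from $\mathcal{C}(X,\Sigma)$ to the set of conjugacy classes of representations of $\pi_1M$ is injective on all of $\mathcal{C}(X,\Sigma)$. Every self-homeomorphism of $(X,\Sigma)$ which preserves the conjugacy class of the holonomy of a structure has the same outer action on $\pi_1M$ as an isometry of that structure.
\end{cor}

The strategy for Theorem \ref{main} is as follows. Given a half-space $U\subset\Hyp^3$, we regard the distance from $\partial U$ as a height function on $\dev^{-1}(U)$. It is convex along the singular edges, and by admissibility some edge leads upwards from every vertex. So one can always climb along the singular locus, which is exactly what is impossible on a surface. It follows that every path can be pushed into the union of the singular locus and the region of large height.

This has two consequences. By Poincar\'e duality, the components of $\dev^{-1}(U)$ are acyclic. Moreover these components depend only on the holonomy, since two developing maps with the same holonomy agree on the singular locus and stay a bounded distance apart elsewhere. Acyclicity allows us to recover the fibre of $\dev$ over a point $p$ from the components belonging to all half-spaces with $p$ on their boundary. This yields a finite correspondence between $\tM_0$ and $\tM_1$, which turns out to be the graph of an isometry.

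The pushing argument is in the spirit of the Morse theory of Bestvina and Brady, cf.~\cite{BB}, and of the controlled connectivity of Bieri and Geoghegan, cf.~\cite{BG}. The inversion formula is an instance of the Radon and Fourier--Sato transforms of sheaves, cf.~\cite{Bry}, \cite{KS}. For links, the holonomy map has also been studied by Yoshida on a larger space of structures with holes, cf.~\cite{Yos2}. Theorem \ref{local} enters only in the proof of Theorem \ref{finite}.

\section{Half-spaces in cone-3-manifolds}

In this section $X$ is admissible and $\Gamma=\pi_1M$. Homology and cohomology have real coefficients.

\subsection{Geometric properties of cone-3-manifolds}

We use the bound on the cone-angles only through the following lemma and the fact that meridians of edges have nontrivial holonomy.

\begin{lemma}\label{link}
Let $S$ be the link of a vertex of $X$. Every point of $S$ has distance $<\pi/2$ from some cone-point. Furthermore there are two cone-points which are joined by a smooth geodesic arc of length in $(0,\pi)$.
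\end{lemma}

\begin{pf}
By Alexandrov's theorem, a spherical cone-metric on $S^2$ with cone-angles $<2\pi$ is isometric to the boundary of a convex polyhedron in $\Sph^3$, possibly a doubly covered polygon, cf.~\cite{Ale}, \cite{LT}. If this polyhedron contained two antipodal points, it would be a suspension and $S$ would have at most two cone-points. So it lies in an open hemisphere, each face is the convex hull of its vertices, and these are cone-points of $S$. A point of a face is a nonnegative linear combination of the vertices of that face, hence has positive scalar product with one of them. Any side of a face gives the required arc.
\end{pf}

Let $Y$ be the metric completion of $\tM$ and let $\tS=Y\setminus\tM$. We call the points of $\tM$ smooth and those of $\tS$ singular. The action of $\Gamma$ and the developing map extend to $Y$. A small ball around a singular point is a cone over the completion of a connected covering of the smooth part of a link in $X$. Therefore $Y$ is locally contractible, though in general not locally compact, and for open $O\subset Y$ the components of $O$ correspond bijectively to those of $O\cap\tM$. Lemma \ref{link} remains true for the links of vertices in $Y$, by lifting arcs.

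The set $\tS$ is a countable graph. Its {\em edges} are compact segments between vertices, or complete lines covering the circles in $\Sigma$. Each edge is mapped isometrically into a geodesic by $\dev$. The link of an interior point of an edge develops onto the whole sphere of directions, because the angle around the edge in $Y$ is infinite or a multiple of $2\pi$. As $X$ is compact, there is $r_0>0$ such that
\begin{equation}\label{near}
\begin{minipage}{0.85\textwidth}
two singular points at distance $\leq2r_0$ lie on a common edge, or on two edges with a common vertex.
\end{minipage}
\end{equation}

Let $U\subset\Hyp^3$ be an open half-space. We denote by $h=h_U$ the signed distance from $\partial U$, positive on $U$, and also its composition with $\dev$. We call $h$ the {\em height} and put
$$
Y_U=\{h>0\}\subset Y\,,\qquad \tM_U=Y_U\cap\tM\,.
$$
Lines and planes orthogonal to $\partial U$ are called {\em vertical}. A vertical segment in $Y$ is a path which develops at unit speed into a vertical line. Almost every vertical line misses the countably many developed edges. Hence every component of $\tM_U$ contains points of arbitrarily large height.

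\subsection{Pushing paths upwards}

\begin{prop}\label{push}
Let $U$ be an open half-space and let $T>0$. Let $\gamma$ be a path in $Y_U$ such that each endpoint is singular or has height $>T$. Then $\gamma$ is homotopic in $Y_U$, relative to its endpoints, to a finite concatenation of paths each of which lies in $\tS$ or in $\{h>T\}$.
\end{prop}

\begin{pf}
Replacing $U$ by a slightly smaller half-space preserves the hypothesis and strengthens the conclusion. The half-spaces whose closure lies in $U$ form an open set, so we may assume:
\begin{enumerate}
\item[(G1)] No edge develops into a vertical line.
\item[(G2)] No two edges with a common vertex develop into distinct lines which span a vertical plane.
\end{enumerate}
By (\ref{near}), a vertical segment of length $\leq2r_0$ then contains at most one singular point.

For $c>0$, a {\em $c$-path} will be a finite concatenation of paths each of which lies in $\tS\cap Y_U$ or in $\{h>c\}$. The path $\gamma$ is a $c$-path for small $c$. Choose $0<r\leq r_0$ such that $(T-c)/r$ is a positive integer. By induction it is enough to prove the following: a path in $\{h>c\}$, each of whose endpoints is singular or has height $>c+r$, is homotopic to a $(c+r)$-path. All homotopies fix endpoints.

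An {\em upright} at $z\in\tS$ is an ascending vertical segment of length $r$ which starts at $z$. It is smooth except at $z$. Every direction at $z$ which develops to the upward vertical is the initial direction of an upright.

\medskip\noindent
Step 1: An upright at a point $z$ with $h(z)>c$ is homotopic to a $(c+r)$-path.

\medskip\noindent
If $z$ is an interior point of an edge $e$, the upright moves continuously with $z$ along the whole of $e$, including its endpoints. Indeed, the uprights sweep out the lift of a strip in a vertical plane, and no singular point off $e$ can obstruct them. The function $f=\sinh h$ satisfies $f''=f$ along $e$. We move $z$ in a direction in which $f'\geq0$, so that the height increases from then on.

Suppose that $z$ is a vertex, or that we have reached one. Let $\xi$ be the initial direction of the upright. By Lemma \ref{link}, a cone-point of the link nearest to $\xi$ has distance $<\pi/2$ from $\xi$, and a shortest arc to it is smooth. The cone over this arc is a sector in a vertical plane, bounded by the upright and an edge $e'$. So the upright can be moved continuously along $e'$, and $f'>0$ at the start. Along $e'$ the value of $f$ is multiplied by at least $\cosh l>1$, where $l$ is the minimal length of a compact edge.

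After finitely many such moves the foot of the upright has height $>c+r$. During the motion the foot stays in $\tS\cap\{h>c\}$ and the top stays in $\{h>c+r\}$. The surface which has been swept out provides the homotopy.

\medskip\noindent
Step 2: The general case.

\medskip\noindent
We may move a singular endpoint along $\tS$ into the interior of an edge, and a smooth endpoint slightly within $\{h>c+r\}$. After a homotopy in $\{h>c\}$, the path consists of a smooth polygonal path $\beta$ and, at each singular endpoint, a short initial piece of an upright. For a smooth point $y$, let $V(y)$ be the ascending vertical segment from $y$ of length $r$, stopped if it reaches $\tS$.

The segments $V(y)$ at the two ends of $\beta$ can be assumed smooth. If $y$ lies on an upright this is automatic, since $2r\leq2r_0$. We choose the remaining corners of $\beta$ in general position. Then $V(y)$ is smooth at every corner, and every side of $\beta$ spans a vertical plane which contains no developed edge. This plane contains no developed vertex either, except possibly on the vertical lines through the ends of $\beta$.

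Suppose that $V(\beta(s_0))$ reaches a singular point $z$. Then $z$ is an interior point of an edge, and this edge is transverse to the vertical plane. For $s\neq s_0$ close to $s_0$, the segment $V(\beta(s))$ passes the edge on one side or the other, and then runs close to one of two uprights at $z$. In particular it is smooth. So the closed set of such parameters $s_0$ is discrete, hence finite.

The segments $V(\beta(s))$ therefore sweep out a strip with finitely many vertical slits. It gives a homotopy from our path to a concatenation of paths in $\{h>c+r\}$ and of vertical segments which join singular points of height $>c$ to $\{h>c+r\}$. Each of the latter differs from an upright by a path in $\{h>c+r\}$. Now Step 1 applies.
\end{pf}

\subsection{Vanishing of homology}

\begin{prop}\label{acyclic}
For every open half-space $U$ and every $k\geq1$ we have $H_k(\tM_U)=0$. Moreover $H_k(\tM)=0$ for $k\geq1$.
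\end{prop}

\begin{pf}
Homology commutes with increasing unions. So we may assume that $\partial U$ contains no developed vertex and no developed edge. In this proof $h$ denotes the height with respect to the {\em opposite} half-space. Let
$$
F=\tM\setminus\tM_U=\{h\geq0\}\cap\tM\,.
$$
This is a 3-manifold with boundary, closed in $\tM$. It has no compact component, since $h$ has no local maximum. Thus $H^0_c(F)=0$. We claim that also $H^1_c(F)=0$.

Let $\omega$ be a closed 1-form on $F$ with compact support $K$. It vanishes near $\tS$, and on $\{h>T\}$ for some $T>0$. It can therefore be integrated along paths in $\{h>0\}\subset Y$, and the integral is homotopy invariant. Let $W$ be the union of $\tS\cap\{h>0\}$ and $\{h>T\}$. By Proposition \ref{push}, the integral of $\omega$ vanishes along every path with endpoints in $W$. As $W$ meets every component of $\{h>0\}$, we obtain a primitive $\psi$ of $\omega$ which vanishes on $W$. It extends smoothly to $\partial F$ and is locally constant outside $K$.

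We have to show that $\psi$ has compact support. Let $y_n\in F\setminus K$ with $\psi(y_n)\neq0$. The ascending vertical segment from $y_n$ must meet $K$ before it meets $W$. Let $k_n$ be its first point in $K$. Then $\psi\neq0$ on $[y_n,k_n)$. After passing to a subsequence, $k_n\rightarrow k\in K$ and the lengths of the segments converge to some $\lambda\leq T$. If the descending vertical segment of length $\lambda$ from $k$ is smooth, then $y_n$ converges in $\tM$.

Otherwise let $z$ be its first singular point, so that $h(z)\geq0$. Choose a small ball $B$ around $z$ disjoint from $K$, and a point $w\in B$ on the segment just above $z$. Then $w$ can be joined to $\tS$ within $B\cap\{h>0\}$. This is clear if $h(z)>0$. If $h(z)=0$, then $z$ lies on an edge transverse to the level set, and we use the sector between $[z,w]$ and the ascending half of that edge. It follows that $\psi=0$ near $w$. But $w$ is a limit of points of the segments $[y_n,k_n)$, a contradiction. This proves the claim.

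Next let $\omega$ be a closed 1-form with compact support on $\tM$. Choose $U$ such that the support lies in the interior of $F$. The primitive $\psi$ is then locally constant near $\partial F$. The components of $\partial F$ are immersed in a plane and hence noncompact, so $\psi$ vanishes near $\partial F$ and extends by zero. Therefore $H_2(\tM)\cong H^1_c(\tM)=0$. Clearly $H_1(\tM)=H_3(\tM)=0$.

Finally, Poincar\'e--Lefschetz duality gives
$$
H_k(\tM,\tM_U)\cong H^{3-k}_c(F)=0\quad\text{for }k=2,3\,.
$$
The exact sequence of the pair yields $H_1(\tM_U)=H_2(\tM_U)=0$. The higher groups vanish because $\tM_U$ is a 3-manifold without compact components.
\end{pf}

\subsection{An inversion formula}

Fix $p\in\Hyp^3$ and let $S_p$ be the unit sphere in $T_p\Hyp^3$. For $v\in S_p$ let $U_v$ be the open half-space with $p$ on its boundary and inner normal $v$. We write $\tM_v$ for $\tM_{U_v}$.

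A family of classes $a_v\in H_0(\tM_v)$, $v\in S_p$, is called {\em continuous} if every $v_0\in S_p$ has a neighbourhood on which all the $a_v$ are represented by one and the same 0-chain.

Let $P=\dev^{-1}(p)\cap\tM$, a closed discrete subset of $\tM$. We identify $T_y\tM$ with $T_p\Hyp^3$ for $y\in P$. Such a point defines the continuous family
$$
[y]_v=[\exp_y(\varepsilon v)]\in H_0(\tM_v)\,,
$$
where $\varepsilon>0$ is small. Let $\R[P]$ be the space of finite formal linear combinations of points of $P$.

\begin{prop}\label{radon}
For every continuous family $(a_v)$ there is a unique element $\sum n_iy_i$ of $\R[P]$ such that $a_v=\sum n_i[y_i]_v$ for all $v\in S_p$.
\end{prop}

\begin{pf}
Consider the oriented 5-manifold
$$
Z=\{(y,v)\in\tM\times S_p: y\in\tM_v\}\,.
$$
The first projection makes $Z$ a bundle of open hemispheres over $\tM\setminus P$. Since $H_2(\tM)=H_3(\tM)=0$, we get
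$$
H^3_c(Z)\cong H_2(Z)\cong H_2(\tM\setminus P)\cong H_3(\tM,\tM\setminus P)\cong\R[P]\,.
$$
The point $y\in P$ corresponds to the sphere $s_y=\{(\exp_y(\varepsilon v),v):v\in S_p\}$ in $Z$.

Let $\pi:Z\rightarrow S_p$ be the second projection. We use the Leray spectral sequence with compact supports, cf.~\cite[Chapter II]{KS}. The stalk of the sheaf $R^q\pi_!\R$ at $v$ is
$$
H^q_c(\tM_v)\cong H_{3-q}(\tM_v)\,.
$$
By Proposition \ref{acyclic} it vanishes for $q\neq3$. Hence restriction to the fibres is an isomorphism from $H^3_c(Z)$ onto the space of global sections of $R^3\pi_!\R$.

A point $a\in\tM_{v_0}$ is Poincar\'e dual to a 3-form supported in a small ball around $a$. This ball lies in $\tM_v$ for all $v$ near $v_0$, so the form defines a local section with values $[a]\in H_0(\tM_v)$. Such sections span the stalks. Therefore the global sections are exactly the continuous families.

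The sphere $s_y$ meets the fibre over $v$ transversely in the single point $\exp_y(\varepsilon v)$. So, up to a universal sign, it corresponds to the family $([y]_v)$.
\end{pf}

\section{Global rigidity}

\subsection{The holonomy determines the structure}

Let $X_0$, $X_1$ and $\phi$ be as in Theorem \ref{main}. The objects of the previous section will carry an index $0$ or $1$. We identify both fundamental groups with $\Gamma$ by means of $\phi$. After composing $\dev_1$ with an isometry of $\Hyp^3$, both developing maps are equivariant with respect to the same representation $\rho$. The homeomorphism $\phi$ lifts to an equivariant homeomorphism $\tM_0\rightarrow\tM_1$. By the local cone structure the lift extends to a homeomorphism $\tp:Y_0\rightarrow Y_1$.

\begin{lemma}\label{normalize}
After an isotopy of $\phi$ through homeomorphisms of pairs, we have $\dev_1\circ\,\tp=\dev_0$ on $\tS_0$. Furthermore there is $D>0$ such that
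$$
d(\dev_1(\tp(y)),\dev_0(y))\leq D\quad\text{for all }y\in Y_0\,.
$$
\end{lemma}

\begin{pf}
Let $z$ be a vertex of $\tS_0$. The image under $\rho$ of its stabilizer fixes both $\dev_0(z)$ and $\dev_1(\tp(z))$. By Lemma \ref{link} this group contains nontrivial rotations about two distinct lines, so it has only one fixed point. Hence the two points agree. Consequently a compact edge $e$ and its image $\tp(e)$ develop onto the same segment.

If $e$ covers a circle, some $\lambda\in\Gamma$ acts on $e$ as a nontrivial translation. Then $\rho(\lambda)$ is loxodromic, and both $e$ and $\tp(e)$ develop onto its axis.

So $\dev_1^{-1}\circ\dev_0$, taken edge by edge, is an equivariant homeomorphism $\tS_0\rightarrow\tS_1$. It is equivariantly isotopic to $\tp|_{\tS_0}$ by linear interpolation on each edge. This isotopy descends to $\Sigma_0$ and extends to $X_0$, with support near $\Sigma_0$. The distance in the second assertion is continuous and $\Gamma$-invariant, hence bounded.
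\end{pf}

\begin{lemma}\label{transfer}
For every open half-space $U$ there is an isomorphism
$$
\tau_U:H_0(\tM_{0,U})\rightarrow H_0(\tM_{1,U})
$$
such that $\tau_U[y]=[\tp(y)]$ for all smooth points $y$ with $h_U(y)>D$.
\end{lemma}

\begin{pf}
Every component of $\tM_{0,U}$ contains such points. Let $y$ and $y'$ be two of them in the same component. By Proposition \ref{push} they are joined by a path in
$$
(\tS_0\cap Y_{0,U})\cup\{h_U>D\}\,.
$$
By Lemma \ref{normalize}, $\tp$ maps this set into $Y_{1,U}$. So $\tp(y)$ and $\tp(y')$ lie in the same component of $Y_{1,U}$, hence of $\tM_{1,U}$. Thus $\tau_U$ is well-defined. The same construction applies to $\tp^{-1}$, and using points of height $>2D$ we see that it gives the inverse.
\end{pf}

For $p\in\Hyp^3$ let $P_j\subset\tM_j$ be the fibre of $\dev_j$ over $p$. We write $\tau_v$ for $\tau_{U_v}$.

\begin{lemma}\label{theta}
There is a unique isomorphism $\Theta:\R[P_0]\rightarrow\R[P_1]$ such that, whenever $\Theta(y)=\sum n_iy_i$ for $y\in P_0$, we have
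\begin{equation}\label{relation}
\tau_v[y]_v=\sum n_i[y_i]_v\quad\text{for all }v\in S_p\,.
\end{equation}
It is locally constant in the following sense. If $y^*\in\tM_0$ is close to $y$, and $y_i^*$ is the point close to $y_i$ with $\dev_1(y_i^*)=\dev_0(y^*)$, then $\Theta(y^*)=\sum n_iy_i^*$.
\end{lemma}

\begin{pf}
Let $y\in P_0$ and $v_0\in S_p$. Choose a path $\gamma$ in $\tM_{0,v_0}$ from $\exp_y(\varepsilon v_0)$ to a point $y'$ of height $>D$. For $v$ near $v_0$, the path still lies in $\tM_{0,v}$ and the height of $y'$ is still $>D$. So $\tau_v[y]_v=[\tp(y')]$ for these $v$. Therefore the family $(\tau_v[y]_v)$ is continuous, and Proposition \ref{radon} defines $\Theta(y)$. In the same way the maps $\tau_v^{-1}$ define a linear map $\Theta'$ in the other direction. By the uniqueness in Proposition \ref{radon}, it is inverse to $\Theta$.

Relation (\ref{relation}) at $v_0$ says that
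$$
\tp(y')-\sum n_i\exp_{y_i}(\varepsilon v_0)
$$
bounds a 1-chain $b$ in $\tM_{1,v_0}$. Let $(p^*,v^*)$ be close to $(p,v_0)$ in the unit tangent bundle of $\Hyp^3$, and let $y^*$, $y_i^*$ be the points over $p^*$ close to $y$, $y_i$. By compactness, $\gamma$ and $b$ still develop into $U_{v^*}$, and $y'$ still has height $>D$. The points $\exp_y(\varepsilon v_0)$ and $\exp_{y_i}(\varepsilon v_0)$ represent $[y^*]_{v^*}$ and $[y_i^*]_{v^*}$, since a half-space meets a small ball in a convex set. Hence
$$
\tau_{v^*}[y^*]_{v^*}=\sum n_i[y_i^*]_{v^*}\,.
$$
As $S_p$ is compact, this holds for all $v^*\in S_{p^*}$ once $p^*$ is close enough to $p$. By uniqueness, $\Theta(y^*)=\sum n_iy_i^*$.
\end{pf}

We can now prove the main theorem. By Lemma \ref{theta}, the pairs $(y,y')$ such that $y'$ occurs in $\Theta(y)$ with nonzero coefficient form a finite covering space of $\tM_0$. It is nonempty because $\Theta$ is injective, and trivial because $\tM_0$ is simply connected. So there are constants $n_i\neq0$ and maps
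$$
\Phi_1,\ldots,\Phi_k:\tM_0\rightarrow\tM_1\,,\qquad \dev_1\circ\,\Phi_i=\dev_0\,,
$$
with pairwise distinct values at every point, such that $\Theta(y)=\sum n_i\Phi_i(y)$. Each $\Phi_i$ is a local isometry.

\begin{lemma}
We have $k=1$, and $\Phi_1$ is $\Gamma$-equivariant.
\end{lemma}

\begin{pf}
The construction of $\Theta$ is equivariant. So $\Gamma$ permutes the maps $\Phi_i$ by conjugation, and a subgroup $\Gamma'$ of finite index commutes with all of them. The function $y\mapsto d(\Phi_i(y),\Phi_j(y))$ is 2-Lipschitz for the path metrics and is $\Gamma'$-invariant. Since $\tM_0/\Gamma'$ has finite diameter, the function is less than some constant $L$.

Let $y\in\tM_0$ and $v\in S_p$, where $p=\dev_0(y)$. Choose a path in $\tM_{0,v}$ from $\exp_y(\varepsilon v)$ to a point $y'$ of height $>L$. Its images under $\Phi_i$ and $\Phi_j$ lie in $\tM_{1,v}$. Their endpoints $\Phi_i(y')$ and $\Phi_j(y')$ have height $>L$ and are joined by a smooth path of length $<L$, which must then lie in $\tM_{1,v}$ as well. Therefore
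$$
[\Phi_i(y)]_v=[\Phi_j(y)]_v\quad\text{for all }v\in S_p\,.
$$
By the uniqueness in Proposition \ref{radon}, $\Phi_i(y)=\Phi_j(y)$. Hence $k=1$, and all of $\Gamma$ commutes with $\Phi_1$.
\end{pf}

By symmetry, $\Theta'$ is also a multiple of a single equivariant local isometry $\tM_1\rightarrow\tM_0$. This map is inverse to $\Phi_1$, since $\Theta'$ is inverse to $\Theta$. So $\Phi_1$ descends to an isometry $M_0\rightarrow M_1$ which induces $\phi_*$. It extends to an isometry of the metric completions $X_0\rightarrow X_1$, taking $\Sigma_0$ to $\Sigma_1$. This finishes the proof of Theorem \ref{main}.

\begin{rem}\label{dehn}
Let $M$ be the interior of a compact 3-manifold with torus boundary components. Suppose that it carries a hyperbolic structure in which every end has a singularity of Dehn surgery type, cf.~\cite{CHK}. Such an end is the quotient of the universal cover of a punctured tube, with cylindrical coordinates $(r,\theta,z)$, by a lattice of translations in $(\theta,z)$. The completion $Y$ has the same local structure as for a cone-manifold whose singular locus is a link, so Section 2 applies unchanged.

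If two such structures have the same holonomy, then the axes agree and so do the $z$-components of corresponding lattices. The marking can therefore be chosen so that near each end it preserves $r$ and $z$ and is linear in $(\theta,z)$. This replaces Lemma \ref{normalize}, and the rest of the proof is the same. So these structures are also determined by their holonomy.
\end{rem}

\subsection{Counting structures with given cone-angles}

Let $(X,\Sigma)$ and the cone-angles $\alpha=(\alpha_1,\ldots,\alpha_N)$ be as in Theorem \ref{finite}. Let $\mu_1,\ldots,\mu_N\in\Gamma$ be the meridians. A {\em vertex group} is the image in $\Gamma$ of the fundamental group of the smooth part of the link of a vertex. We identify $\Isom^+\Hyp^3$ with the identity component $G$ of $\mathrm{O}(3,1)$.

Let $R_\alpha$ be the space of representations $\rho:\Gamma\rightarrow G$ with the following two properties:
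\begin{enumerate}
\item Every vertex group and every meridian has a fixed point in $\Hyp^3$.
\item $\tr\rho(\mu_i)=2+2\cos\alpha_i$ for $i=1,\ldots,N$.
\end{enumerate}
The holonomy of any structure with cone-angles $\alpha$ lies in $R_\alpha$.

\begin{lemma}\label{component}
The conjugacy class of such a holonomy $\rho$ is a connected component of $R_\alpha$.
\end{lemma}

\begin{pf}
The conjugacy class is connected, since $G$ is. We show that it is closed and open.

\medskip\noindent
{\bf(closedness)} The representation $\rho$ fixes no point at infinity. Otherwise the unit vector field pointing to such a point would descend to $M$ and have divergence $-2$. The boundaries of small neighbourhoods of $\Sigma$ have arbitrarily small area, so the divergence theorem would give $\operatorname{vol}(M)=0$.

Now suppose that $g_n\rho g_n^{-1}$ converges, and let $o\in\Hyp^3$. The generators of $\Gamma$ move the points $g_n^{-1}o$ by bounded amounts, so any accumulation point of this sequence at infinity would be fixed by $\rho$. Hence $(g_n)$ is bounded and the limit is conjugate to $\rho$.

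\medskip\noindent
{\bf(openness)} Let $\rho'\in R_\alpha$ be close to $\rho$. Choose a geodesic triangulation of the cone-manifold in which $\Sigma$ is a subcomplex, and lift it to $Y$. We move the developed vertices of this triangulation slightly, so that they become $\rho'$-equivariant.

A vertex of $\tS$ is sent to the fixed point of its stabilizer. This point is close to the old one, being the intersection of two rotation axes, cf.~Lemma \ref{link}. Subdivision points on a compact edge are placed on the segment between the new endpoints. Subdivision points on a line covering a circle are placed on the axis of the longitude. The meridian fixes this axis pointwise, because it commutes with the longitude and has a fixed point. The remaining vertices have trivial stabilizers and are placed anywhere nearby.

The straight tetrahedra with these vertices are nondegenerate, and they glue to a cone-manifold structure close to the given one, with holonomy $\rho'$. Its angles around the edges of the triangulation are close to the old ones and have the same cosines, so they are the same. By Theorem \ref{local}, $\rho'$ is conjugate to $\rho$.
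\end{pf}

\begin{lemma}\label{count}
There is a universal constant $C$ such that $R_\alpha$ has at most $C^t$ connected components.
\end{lemma}

\begin{pf}
Let $Q$ be the complement of the open star of $\Sigma$ in the second barycentric subdivision. It is a deformation retract of $M$ with $O(t)$ simplices. A representation is given by matrices $g_e\in\mathrm{O}(3,1)$ on the oriented edges of $Q$ which satisfy the cocycle relations and are trivial on a maximal tree.

The vertex groups and the meridians are carried by connected subcomplexes and edge loops of total size $O(t)$. A fixed point of such a group is encoded by vectors $x_w$ at the vertices $w$ of the subcomplex, with $\langle x_w,x_w\rangle=-1$, which the matrices $g_e$ transport into each other along its edges. To express the traces of the meridians we introduce the partial products along the loops as further variables.

In this way $R_\alpha$ becomes the continuous image of an open and closed part of a real algebraic set in $\R^n$, $n=O(t)$, which is defined by equations of degree $\leq2$. By Milnor's theorem such a set has at most $2\cdot3^{n-1}$ components, cf.~\cite{Mil}.
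\end{pf}

By Theorem \ref{main}, non-isometric structures on $(X,\Sigma)$ with cone-angles $\alpha$ have non-conjugate holonomies. By Lemma \ref{component} these lie in different components of $R_\alpha$, and Lemma \ref{count} bounds the number of components. This finishes the proof of Theorem \ref{finite}.

\begin{thebibliography}{MWYY}

\bibitem[Ale]{Ale} A.~D.~Alexandrov, {\em Convex Polyhedra}, Springer Monographs in Mathematics, 2005.

\bibitem[BB]{BB} M.~Bestvina, N.~Brady, {\em Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BG]{BG} R.~Bieri, R.~Geoghegan, {\em Connectivity properties of group actions on non-positively curved spaces}, Mem. Amer. Math. Soc. 161 (2003).

\bibitem[BLP]{BLP} M.~Boileau, B.~Leeb, J.~Porti, {\em Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).

\bibitem[Bry]{Bry} J.-L.~Brylinski, {\em Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).

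\bibitem[CHK]{CHK} D.~Cooper, C.~Hodgson, S.~Kerckhoff, {\em Three-dimensional Orbifolds and Cone-Manifolds}, MSJ Memoirs 5, 2000.

\bibitem[HK]{HK} C.~Hodgson, S.~Kerckhoff, {\em Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998), 1--59.

\bibitem[Izm]{Izm} I.~Izmestiev, {\em Examples of infinitesimally flexible 3-dimensional hyperbolic cone-manifolds}, arXiv:0910.2876.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, {\em Sheaves on Manifolds}, Grundlehren 292, Springer, 1990.

\bibitem[Koj]{Koj} S.~Kojima, {\em Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. 49 (1998).

\bibitem[LT]{LT} F.~Luo, G.~Tian, {\em Liouville equation and spherical convex polytopes}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[LY]{LY} F.~Luo, T.~Yang, {\em Volume and rigidity of hyperbolic polyhedral 3-manifolds}, J. Topol. 11 (2018).

\bibitem[MM]{MM} R.~Mazzeo, G.~Montcouquiol, {\em Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra}, J. Differential Geom. 87 (2011), 525--576.

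\bibitem[MWYY]{MWYY} Y.~Meng, B.~Wu, T.~Yang, Y.~Yang, {\em On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.

\bibitem[Mil]{Mil} J.~Milnor, {\em On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem[Mon]{Mon} G.~Montcouquiol, {\em Deformations of hyperbolic convex polyhedra and cone-3-manifolds}, Geom. Dedicata 166 (2013).

\bibitem[Wei1]{Wei1} H.~Weiss, {\em Global rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. 76 (2007), arXiv:math/0504117.

\bibitem[Wei2]{Wei2} H.~Weiss, {\em The deformation theory of hyperbolic cone-3-manifolds with cone-angles less than $2\pi$}, Geom. Topol. 17 (2013), 329--367.

\bibitem[Yos1]{Yos1} K.~Yoshida, {\em Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles}, arXiv:1909.06622.

\bibitem[Yos2]{Yos2} K.~Yoshida, {\em Holed cone structures on 3-manifolds}, preprint.

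\end{thebibliography}

\end{document}
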